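# The tame Gieseker conjecture via twisted Frobenius periodicity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a normal variety over an algebraically closed field of characteristic $p>0$ whose tame fundamental group is trivial. We prove that every regular singular stratified bundle on $X$ is trivial. This answers a question of Esnault and Kindler, without assuming resolution of singularities. We also extend a theorem of Esnault and Srinivas from $\overline{\mathbb F}_p$ to every algebraically closed field of characteristic $p$.

## 1. Introduction

Let $k$ be algebraically closed of characteristic $p>0$, and let $F$ denote absolute Frobenius. Varieties are integral, separated and of finite type. A *stratified bundle* on a variety $X$ is a sequence $E=(E_n)_{n\ge0}$ of vector bundles with identifications $F^*E_{n+1}=E_n$. For smooth $X$ these are the $\mathcal O$-coherent $\mathcal D$-modules [Gi]. We call $E$ *trivial* if there are frames $f_n$ of $E_n$ with $F^*f_{n+1}=f_n$. It suffices to find them for large $n$.

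By the Malcev–Grothendieck theorem, a smooth complex variety with trivial étale fundamental group has no nontrivial regular singular connections. Gieseker [Gi] conjectured the analogue for projective varieties in characteristic $p$. Esnault [Es, Question 3.1(ii)] and Kindler [Ki1] asked for the full analogue:

> If $X$ is smooth and $\pi_1^{\rm tame}(X)=1$, is every regular singular stratified bundle on $X$ trivial?

**Previous results.** To my knowledge, the best results are the following.

- Esnault and Mehta [EM] proved the smooth projective case. Langer and Zhang [LZ] extended it to normal proper varieties. Relative versions for projective varieties appear in [SZ, La2].
- For open varieties, Kindler [Ki1] treated bundles with abelian monodromy. Battiston [Ba] treated certain quasi-homogeneous spaces.
- Esnault and Srinivas [ES] proved Theorem B below for $k=\overline{\mathbb F}_p$.

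The question was open even for complements of normal crossings divisors in smooth projective varieties.

**Theorem A.** *Let $X$ be a normal variety over $k$ with $\pi_1^{\rm tame}(X)=1$. Then every regular singular stratified bundle on $X$ is trivial.*

**Theorem B.** *Let $X$ be the smooth locus of a normal projective variety over $k$. If $\pi_1^{\text{ét}}(X)=1$, then every stratified bundle on $X$ is trivial.*

**Corollary C.** *If $X$ is normal and $\pi_1^{\rm tame}(X)$ is finite, then every regular singular stratified bundle on $X$ comes from a representation of $\pi_1^{\rm tame}(X)$.*

We do not settle the version with wild ramification on arbitrary open varieties, or the relative versions in [Es].

**Method.** Esnault [Es, §5.3] identified the obstacle: the extensions of the $E_n$ to a compactification do not have the same Chern classes. Sun, Yang and Zuo [SYZ] overcome a similar obstacle for Higgs–de Rham flows. They twist the flow so that it returns to a fixed moduli space, find periodic points by Hrushovski's theorem, and turn these into representations.

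We apply this idea with zero Higgs field, replacing their twist by a line bundle with a modification along the boundary. The new difficulty is that our twist varies with $n$, in general aperiodically. We handle this with a closing lemma for words of twists (§5) and a recurrence argument (§7).

The use of Hrushovski's theorem for stratified bundles goes back to [EM]. The reduction to surfaces in §3 follows [ES], and the local decomposition there is a form of Gieseker's theory of exponents. Lifting periodic points from finite fields is an idea found in [Fa].

## 2. Regularity and tameness

### Norms

Let $(K,v)$ be a discretely valued field with uniformizer $t$ and $v(t)=1$. A *norm* on a finite-dimensional $K$-vector space is a function $\nu$ admitting an *orthogonal basis* $(e_j)$. This means that $\nu(e_j)\in\mathbb R$ and
$$\nu\Big(\sum a_je_j\Big)=\min_j\big(v(a_j)+\nu(e_j)\big).$$
The basis is *orthonormal* if all $\nu(e_j)=0$.

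Norms with values in $\frac1h\mathbb Z$ correspond to decreasing chains of lattices $\Lambda^a=\{\nu\ge a\}$ with $\Lambda^{a+1}=t\Lambda^a$. Any basis of $\Lambda^a$ whose reduction is adapted to the flag in $\Lambda^a/t\Lambda^a$ is orthogonal.

We will often *transport* norms. Let $\iota:(K,v)\to(K',v')$ satisfy $v'\iota=\epsilon v$ with $\epsilon>0$. Let $w$ be a nondecreasing real function on the finite values of $\nu$, with $w(a+1)=w(a)+\epsilon$. Declare $(\iota^*e_j)$ orthogonal, with values $w(\nu(e_j))$.

The resulting norm is independent of the orthogonal basis. Indeed, if $e'_l=\sum g_{jl}e_j$ is another one, then $v(g_{jl})+\nu(e_j)\ge\nu(e'_l)$. Applying $w$ gives one inequality between the two candidate norms, and symmetry gives the other.

### Regular singularities

Let $X$ be normal and $K=k(X)$. A nontrivial valuation of $K/k$ is *divisorial* if its residue field has transcendence degree $\dim X-1$. It becomes a prime divisor after finitely many blow-ups of its centre on a proper model [KM, Lemma 2.45].

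A norm on the generic fibre $E_{0,K}$ is *flat* if it is $\mathbb Z$-valued and, for every $n$, has an orthogonal basis of the form $(F^{n*}e_j)$ with $e_j\in E_{n,K}$. We call $E$ *regular singular* if it has a flat norm at every divisorial valuation.

For smooth $X$, the usual definition [Gi, Ki2] asks for a coherent torsion-free extension, stable under logarithmic differential operators, on every smooth partial compactification with strict normal crossings boundary.

**Lemma 2.1.** *The usual definition implies ours.*

*Proof.* If $v$ has a centre on $X$, use the lattice $E_0\otimes\mathcal O_v$. Otherwise $v$ is the boundary divisor of a smooth partial compactification. We then have a lattice $\Lambda$ stable under logarithmic operators. Let $\nu$ be its $\mathbb Z$-valued norm.

Take local coordinates $t,y_2,\dots,y_d$ and put $q=p^n$. The monomials $b=t^ay^I$ with exponents in $[0,q)$ form a $v$-orthogonal basis of $K$ over $K^q$. Let $\lambda_b$ be the $K^q$-linear operator sending $b$ to $t^a$ and the other monomials to $0$. It preserves every $t^i\mathcal O_v$. Hence all $t^{-i}\lambda_bt^i$ are logarithmic differential operators, and $\lambda_b$ preserves every $t^i\Lambda$. It follows that
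$$\nu\Big(\sum_b b\,F^{n*}e_b\Big)=\min_b\big(v(b)+\nu(F^{n*}e_b)\big).$$
The function $q^{-1}\nu\circ F^{n*}$ on $E_{n,K}$ is given by a chain of lattices, so it is a norm. By the formula, its orthogonal bases pull back to $\nu$-orthogonal bases. ∎

**Lemma 2.2.** *Let $\Omega\supset k$ be algebraically closed of finite transcendence degree. Let $X'$ be a normal $\Omega$-variety with a dominant $k$-morphism to $X$. If $E$ is regular singular, so is its pullback to $X'$.*

*Proof.* Let $v'$ be a divisorial valuation of $\Omega(X')/\Omega$. The residual transcendence degree of $\Omega(X')/K$ is at most its transcendence degree. So $v'|_K$ is trivial or a multiple $\epsilon v$ of a divisorial valuation. In the first case use the lattice $E_{0,K}\otimes\mathcal O_{v'}$. In the second, transport a flat norm by $a\mapsto\epsilon a$. ∎

### Tameness is a finite condition

A Galois cover is *tame at $v$* if its inertia groups above $v$ have order prime to $p$. The group $\pi_1^{\rm tame}(X)$ classifies étale covers that are tame at all divisorial valuations. See [KS] for equivalent definitions when $X$ is smooth.

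**Proposition 2.3.** *Let $X$ be normal and quasi-projective. There is a finite set of divisorial valuations such that every Galois étale cover of $X$ that is tame at these is tame.*

*Proof.* Fix a projective compactification of $X$. By [dJ, Theorem 7.3], it has a smooth projective alteration $Y$, invariant under a finite group $G\subset\operatorname{Aut}Y$, such that:

- $K'=k(Y)^G$ is purely inseparable over $K$;
- the preimage of the boundary lies in a $G$-stable strict normal crossings divisor $\Delta$.

Passing from $K$ to $K'$ changes neither Galois groups nor inertia groups.

Stratify $Y$ by the set of components of $\Delta$ through a point. Consider the finitely many pairs $(\sigma,T)$, where $\sigma\in G$ has $p$-power order and $T$ is a connected component of the reduced fixed locus of $\sigma$ in a stratum. Whenever possible, choose a divisorial valuation $v_{\sigma,T}$ of $k(Y)$ whose inertia group contains $\sigma$ and whose centre, a closed subvariety of $Y$, meets $T$. Our test set consists of the restrictions to $K$ of the $v_{\sigma,T}$ and of the components of $\Delta$.

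Let $K_1$ be the function field of a Galois étale cover that is tame at the test set. Let $\tilde Y$ be the normalization of $Y$ in $k(Y)K_1$, and put $\tilde G=\operatorname{Gal}(k(Y)K_1/K')$. Let $N$ and $N'$ be the normal subgroups fixing $k(Y)$ and $K_1$ respectively.

The map $\tilde Y\to Y$ is étale outside $\Delta$ and tame along $\Delta$. By Abhyankar's lemma, point stabilizers in $N$ have order prime to $p$, and the reduced preimage of each stratum is finite étale over it.

*Claim: if $\tau,\tau'\in\tilde G$ have $p$-power order, lift $\sigma$, and each fix a point above $T$, then $\langle\tau\rangle$ and $\langle\tau'\rangle$ are conjugate.*

Both elements act as $T$-automorphisms on the reduced preimage of $T$. Their fixed loci there are open and closed, so they surject onto $T$. After conjugating by $N$, we may assume that $\tau$ and $\tau'$ fix the same closed point. In its stabilizer, the preimage of $\langle\sigma\rangle$ is an extension of $\langle\sigma\rangle$ by a group of order prime to $p$. Both $\langle\tau\rangle$ and $\langle\tau'\rangle$ are Sylow $p$-subgroups of this extension. The claim follows.

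Now let $\tau\in\tilde G$ have $p$-power order and lie in the inertia group of a divisorial valuation. It fixes the centre on $\tilde Y$ pointwise. Its image $\sigma$ and a closed point of this centre determine a pair $(\sigma,T)$ for which $v_{\sigma,T}$ exists. Lift $\sigma$ to an element $\tau'$ of $p$-power order in an inertia group above $v_{\sigma,T}$. Then $\tau'$ fixes a point above $T$, and $\tau'\in N'$ by hypothesis. By the claim, $\tau\in N'$. Hence $K_1$ is tame. ∎

## 3. Boundedness

Until §8, $X$ is open in a normal projective variety $\bar X$ of dimension $d\ge1$, with a very ample $\mathcal O(1)$. Let $D_1,\dots,D_s$ be the prime divisors outside $X$, with valuations $v_i$. We allow $s=0$.

Let $E$ have rank $r$ and flat norms $\nu_i$ at the $v_i$. Then $\nu_{i,n}=p^{-n}\nu_i\circ F^{n*}$ is a norm on $E_{n,K}$. Let $V_n^a$ be the coherent reflexive extension of $E_n$ to $\bar X$ defined by $\nu_{i,n}\ge a$ for all $i$.

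**Proposition 3.1.** *The family $\{V_n^a:n\ge0,\ 0\le a<1\}$ is bounded if $E$ is regular singular, or if $X$ is the smooth locus of $\bar X$.*

We use Langer's theorem [La1, Theorem 4.4]: reflexive sheaves of fixed rank on $\bar X$ form a bounded family if their degrees are bounded, $\mu_{\max}$ is bounded above, and their Euler characteristics on a generic complete intersection surface are bounded below. For $d=1$ the last condition is omitted.

*Proof.* Write $q=p^n$ and $V=V_0^0$. All implied constants are independent of $n$ and $a$.

**Step 1: slopes.** There is a natural map $F^{n*}V_n^a\to V$, which is an isomorphism on $X$. Its elementary divisors at each $D_i$ have exponents in $[0,2q)$. Hence $\deg V_n^a=O(1)$ and $\mu_{\max}(V_n^a)\le\mu_{\max}(V)/q$.

This settles $d=1$. It also settles the case of the smooth locus, because there the reflexive extensions of the $E_n$ have finitely many Hilbert polynomials [ES, Theorem 2.1]. Assume now that $E$ is regular singular and $d\ge2$.

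**Step 2: reduction to a smooth surface.** Let $\Sigma\subset\bar X_\Omega$ be the geometric generic intersection of $d-2$ hyperplanes. By Bertini, $\Sigma$ is a normal integral surface and its intersections with the $D_i$ are generically reduced. The map $\Sigma\to\bar X$ is flat, since the incidence variety is smooth over $\bar X$. So $V_n^a|_\Sigma$ is the reflexive sheaf defined by the pulled-back norms.

Choose a resolution $\rho:\Sigma'\to\Sigma$ on which the preimage of the boundary is a strict normal crossings divisor. Keep the norms on the strict transforms. Choose flat norms on the other boundary components by Lemma 2.2, and let $V_n'^a$ be the resulting sheaves. Then $\rho_*V_n'^a\subset V_n^a|_\Sigma$ has finite colength, so
$$\chi(V_n^a|_\Sigma)\ge\chi(\rho_*V_n'^a)\ge\chi(V_n'^a).$$
It remains to bound $\chi(V_n^a)$ below when $\bar X$ is a smooth surface with strict normal crossings boundary. In that case $W=F^{n*}V_n^a\subset V$ is an inclusion of vector bundles.

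**Step 3: local form.** Let $z$ be a closed point with local ring $\mathcal O$. Take coordinates $t_1,t_2$ that include equations of the $D_i$ through $z$. We have
$$E_{0,K}=\bigoplus_{\gamma\in[0,q)^2}t^\gamma F^{n*}(E_{n,K}),$$
where $F^{n*}(E_{n,K})$ denotes the $K^q$-subspace of pulled-back vectors.

The projectors $\pi_\gamma$ preserve regularity off the boundary. They do not decrease $\nu_i$ for $D_i\ni z$, because $\nu_i$ is flat and the $t^\gamma$ are $v_i$-orthogonal over $K^q$. So they preserve $V_z$. By Nakayama's lemma, $V_z$ has a basis $e_j=t^{\gamma_j}F^{n*}f_j$.

If $t_i$ is not a boundary coordinate, then $\gamma_{ji}=0$, since $e_j$ has order zero along $t_i=0$. Multiplying $f_j$ by a Laurent monomial in the boundary coordinates, we obtain
$$F^{n*}f_j=\prod_{D_i\ni z}t_i^{b_{ji}}\,e_j,\qquad qa\le b_{ji}<q(a+1),\qquad b_{ji}\equiv-\gamma_{ji}\pmod q.$$
The $f_j$ form a basis of $V_n^a$ at every height-one prime of $\mathcal O$, hence at $z$. So the displayed vectors form a basis of $W_z$.

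**Step 4: the estimate.** Let $W_i\subset V$ consist of the sections that lie in $W$ at the generic point of $D_i$. Locally it is spanned by the $t_i^{b_{ji}}e_j$. The $D_i$-adic filtration of $V/W_i$ has graded pieces
$$(V|_{D_i}/G_{i,m})(-mD_i),\qquad 0\le m<2q.$$
Here $G_{i,m}$ is the subbundle locally spanned by the $e_j$ with $b_{ji}\le m$.

Only finitely many subbundles $G_{i,m}$ occur as $n,a,m$ vary. To see this, fix one point $z\in D_i$ and coordinates with $D_i=\{t_1=0\}$. The operators $\sum_{\gamma_2}\pi_{(\gamma_1,\gamma_2)}$ preserve $t_1V_z$ and commute with $\mathcal O^q$ and $t_2$. They therefore decompose $V_z/t_1V_z$ as a module over $\mathcal O/t_1\mathcal O$. The decomposition for $n+1$ refines that for $n$, so these decompositions stabilize. The stalk of $G_{i,m}$ at $z$ is a sum of their summands, and it determines $G_{i,m}$.

Each graded piece thus has Euler characteristic $O(q)$. The map $V/W\to\bigoplus_iV/W_i$ is injective with cokernel of finite length. Hence $\chi(V/W)\le O(q^2)$.

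By Riemann–Roch,
$$\chi(W)=q^2\operatorname{ch}_2(V_n^a)-\tfrac q2\,c_1(V_n^a)\cdot K_{\bar X}+r\chi(\mathcal O_{\bar X}).$$
Also $q\,c_1(V_n^a)=c_1(V)-\sum m_iD_i$ with $m_i=O(q)$, so $c_1(V_n^a)\cdot K_{\bar X}=O(1)$. Therefore $\operatorname{ch}_2(V_n^a)$ and $\chi(V_n^a)$ are bounded below. ∎

Sections 4–7 prove the following statement.

**Theorem 3.2.** *Assume that the family of Proposition 3.1 is bounded, and that*

$(*)$ *every Galois étale cover of $X$ that is tame at $v_1,\dots,v_s$ is trivial.*

*Then $E$ is trivial.*

## 4. The twisted flow

Fix $h\ge1$ and put $J=\frac1h\mathbb Z$. A *parabolic bundle* over a field $L\supset k$ is a rank $r$ bundle $V$ on $X_L$ with $J$-valued norms $\mu_i$ at the divisors $D_{i,L}$. We require *full support*: every nonzero class of $J/\mathbb Z$ contains a value of some $\mu_i$. Let $V^a$ be the reflexive extension of $V$ defined by $\mu_i\ge a$ for all $i$.

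A *letter* is a strictly increasing map $w:J\to J$ with
$$w(0)=0,\qquad w(a+1)=w(a)+p,$$
that induces a permutation of $J/\mathbb Z$. The set $\mathcal W$ of letters is finite. The *twisted Frobenius pullback* $\Psi_w(V,\mu)$ is $F^*V$ with the norms transported by $w$.

**The orbit attached to $E$.** Let $A_n\subset\mathbb R$ be the union of $\mathbb Z$ and the sets of finite values of the $\nu_{i,n}$. Flatness gives $A_n=pA_{n+1}+\mathbb Z$. So $|A_n/\mathbb Z|$ is nondecreasing, and it is at most $rs+1$. Take $h$ to be its eventual value, and consider only those $n$ for which it is attained.

Let $\beta_n:A_n\to J$ be the increasing bijection fixing $0$. Put
$$x_n=(E_n,\ \beta_n\circ\nu_{i,n}),\qquad w_n(a)=\beta_n\big(p\,\beta_{n+1}^{-1}(a)\big).$$
Then $x_n$ is a parabolic bundle, $w_n$ is a letter, and
$$x_n=\Psi_{w_n}x_{n+1}.\tag{1}$$

**Constant objects.** A letter $w$ is *neutral* if it is the identity on a set $I_w$ of $h$ consecutive elements of $J$ containing $0$. In that case $w$ and $I_w$ determine each other. A parabolic bundle is *$w$-constant* if, in some frame of $V$, each $\mu_i$ has an orthogonal basis of constant vectors with values in $I_w$.

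Such objects are given by $s$ filtrations of $L^r$ indexed by $I_w$. Their sheaves therefore form a bounded family.

**States.** Choose an integer $m$ and a finite set $\Pi$ of polynomials such that all $x_n$ and all constant objects satisfy:

$$\text{for }a\in J\cap[0,1),\ V^a\text{ is }m\text{-regular with Hilbert polynomial in }\Pi.\tag{2}$$

There is a finite set $Z\subset X(k)$ such that, for every object satisfying (2), no nonzero section of $V^0(m)$ vanishes on $Z$. Indeed, these sheaves with a nonzero section form a family of finite type. Vanishing at a point is a closed condition, and $X(k)$ is dense in $X_L$. So Noetherianity gives $Z$.

A *state* is a parabolic bundle satisfying (2), together with frames of its fibres at the points of $Z$. The operation $\Psi_w$ pulls back these frames. As $k$ is perfect, we can frame the $x_n$ so that (1) holds for states.

For neutral $w$, the filtrations with full support and the frames at $Z$ are parametrized by a quasi-projective $\mathbb F_p$-scheme $\mathfrak F_w$. Write $x(y)$ for the state given by $y\in\mathfrak F_w$, and $T_w$ for the set of these states. If $\mathrm{Fr}$ raises coordinates to the $p$-th power, then
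$$\Psi_w\,x(y)=x(\mathrm{Fr}\,y).\tag{3}$$
For other letters put $\mathfrak F_w=T_w=\emptyset$.

**Lemma 4.1.** *There are a quasi-projective $k$-scheme $M$ and a constructible subset $S\subset M$ with the following properties.*

1. *Isomorphism classes of states over $L$ correspond to points of $S(L)$, compatibly with field extensions.*
2. *The partial maps $\Psi_w$ on $S$ and the maps $y\mapsto x(y)$ have constructible graphs.*
3. *If $x\in S(L)$ and $\Psi_wx$ is a state, then $\Psi_wx\in S(L^p)$.*

*Proof.* (1) Trivialize $\mathcal O(1)$ on $Z$. The frames embed $H^0(V^0(m))$ in $L^{r|Z|}$, where it has a unique reduced echelon basis. Record three things: this matrix, the resulting point of a Quot scheme, and the flag of subspaces $H^0(V^a(m))$. These data form a point of a fixed quasi-projective scheme $M$. They determine the state, because each $V^a(m)$ is globally generated.

Conversely, a point of $M$ gives a chain of sheaves and a matrix. It comes from a state exactly when:

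- the sheaves are reflexive, satisfy (2), and have the recorded spaces of sections;
- they agree and are locally free of rank $r$ on $X$;
- at the generic point of each $D_i$ they contain $tV^0$, and the resulting norms have full support;
- the matrix is in reduced echelon form and describes evaluation in frames at $Z$.

These conditions are constructible [EGA IV, §9] and insensitive to field extension.

(2) Let $x$ and $x'$ have sheaves $V^a$ and $V'^a$. Since $w(0)=0$, an isomorphism $\Psi_wx'\cong x$ extends to a map $\phi:F^*V'^0\to V^0$ on $\bar X_L$. Such maps are parametrized by a scheme of finite type over $M\times M$. A map $\phi$ defines an isomorphism of states exactly when it is invertible on $X_L$, respects the frames, and satisfies
$$V^b=\sum_{a\in J\cap[0,1)}t^{\lceil b-w(a)\rceil}\phi(F^*V'^a)\qquad(b\in J\cap[0,1))$$
at the generic point of each $D_i$. These conditions are constructible, so Chevalley's theorem applies. The map $y\mapsto x(y)$ becomes a morphism after stratifying $\mathfrak F_{w,k}$, by generic flatness.

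(3) The absolute Frobenius of $X_L$ factors through the projection $X_L\to X_{L^p}$. So $F^*V$, its orthogonal bases and its frames are all defined over $L^p$. ∎

## 5. A closing lemma

We use Hrushovski's theorem [Hr; Va, Theorem 0.1]. Let $Y$ be a geometrically irreducible variety over $\mathbb F_q$. Then an irreducible correspondence on $Y_{\overline{\mathbb F}_q}$ with both projections dominant meets the graph of every sufficiently high power of the $q$-Frobenius.

**Lemma 5.1.** *Let $Y$ be a smooth $k$-variety, $U\subset Y$ a dense open subset, and $g:U\to Y$ a dominant morphism with $dg=0$. Then $g$ has a periodic orbit in $U(k)$.*

*Proof.* Spread the data out over a finitely generated $\overline{\mathbb F}_p$-subalgebra $R\subset k$. We may assume that $Y_R$ is smooth over $R$ with geometrically irreducible fibres, that $g$ is dominant on each fibre, and that its relative differential vanishes.

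The data on a closed fibre are defined over some $\mathbb F_q$. Hrushovski's theorem gives a point $z$ of $U$ in this fibre with $g(z)=\mathrm{Fr}_q^j(z)$. Then $g^i(z)=\mathrm{Fr}_q^{ij}(z)$ lies in $U$ for all $i$, and $g^n(z)=z$ for some $n\ge1$.

Consider the fixed scheme of $g^n$ in the open subset of $U_R$ where $n$ iterations are defined. It is étale over $R$ by the Jacobian criterion, since $d(g^n)=0$. It is nonempty, so its generic fibre is nonempty and has a $k$-point. ∎

For a word $u=w_0\cdots w_{n-1}$, let $\Psi_u=\Psi_{w_0}\circ\cdots\circ\Psi_{w_{n-1}}$. This is a partial map on $S$, defined where every step gives a state. Its image $C(u)$ is constructible, and
$$C(uu')=\Psi_u(C(u'))\subset C(u).$$
Let $c(u)$ be the pair consisting of the dimension of $\overline{C(u)}$ and its number of top-dimensional components. Put $c(u)=-\infty$ if $C(u)$ is empty. These values are well ordered lexicographically, and $c(uu')\le c(u)$.

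**Lemma 5.2.** *Let $u$ be nonempty. Suppose that $C(uu')\subset C(u')$ and $c(uu')=c(u')\ne-\infty$. Then $\Psi_u$ has a periodic point in $S(k)$. The same holds if $S$ is replaced throughout by a constructible subset.*

*Proof.* The closures of $C(uu')$ and $C(u')$ have the same top-dimensional components. Their generic points $\xi_1,\dots,\xi_l$ lie in both sets.

By Lemma 4.1(1), $\Psi_u$ acts on scheme points and does not increase the transcendence degree of residue fields. Each $\xi_i$ is the image of a point of $C(u')$, which must therefore be some $\xi_j$. So $\Psi_u$ permutes the $\xi_i$, and some power $\Psi_u^n$ fixes $\xi_1$.

By Lemma 4.1(3), this gives a $k$-embedding $k(\xi_1)\to k(\xi_1)^p$. That is a dominant rational self-map of $\overline{\{\xi_1\}}$ with zero differential. By Lemma 4.1(2), it agrees with $\Psi_u^n$ on a dense open subset. Apply Lemma 5.1. ∎

## 6. Periodic states are constant

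From now on we assume $(*)$.

**Lemma 6.1.** *Let $u$ be nonempty, and let $x\in S(k)$ satisfy $\Psi_ux=x$. Then $u$ is a power of a neutral letter $w$, and $x\in T_w$.*

*Proof.* Write $u=w_0\cdots w_{n-1}$ and $q=p^n$, and extend the letters periodically. We also write $u$ for the composite map $J\to J$.

Since $|w(a)-pa|<p$ for every letter, the limits
$$\alpha_l(a)=\lim_{j\to\infty}p^{-j}\,w_{l-j}\circ\cdots\circ w_{l-1}(a)$$
exist. They are nondecreasing and satisfy
$$\alpha_l(0)=0,\qquad\alpha_l(a+1)=\alpha_l(a)+1,\qquad\alpha_l\circ w_l=p\,\alpha_{l+1}.$$
In particular $\alpha_0\circ u=q\alpha_0$. Some power $u^j$ is the identity on $J/\mathbb Z$. Hence $(q^j-1)\alpha_0$ is integer valued.

Write $x=(V,\mu)$, and identify $F^{n*}V$ with $V$ using periodicity. The frames $f$ with $F^{n*}f=f$ form an étale $\mathrm{GL}_r(\mathbb F_q)$-torsor $P\to X$ [LS].

We show that $P$ is tame at each $v_i$. Transport $\mu_i$ by $\alpha_0$ to the tame extension $K(t^{1/(q^j-1)})$, with valuation ring $\mathcal O'$. A $\mu_i$-orthogonal basis can be rescaled there to an orthonormal basis $e$. Because $\alpha_0\circ u=q\alpha_0$, the basis $F^{n*}e$ is orthonormal too. So $F^{n*}e=eA$ with $A\in\mathrm{GL}_r(\mathcal O')$. Thus $P$ extends to the finite étale $\mathcal O'$-scheme
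$$\{g\in\mathrm{GL}_r:Ag^{(q)}=g\},$$
which proves tameness.

By $(*)$, $P$ has a section $f$. This section extends over $\mathcal O'$, so $f$ is orthonormal for every $\alpha_0\circ\mu_i$. By full support, $\alpha_0$ is integer valued. Rotating the word shows the same for every $\alpha_l$.

Consequently $I_l=\alpha_l^{-1}(0)$ consists of $h$ consecutive elements and contains $0$. The map $w_l:I_{l+1}\to I_l$ is strictly increasing and fixes $0$. Hence $I_{l+1}=I_l$ and $w_l$ is the identity on this set. So all the $w_l$ equal one neutral letter $w$.

In the frame $f$, the lattice $\{\mu_i\ge\min I_w\}$ is $\mathcal O_{v_i}^r$. So $\mu_i$ is given by a filtration of $k(D_i)^r$ indexed by $I_w$. Periodicity says that this filtration is invariant under raising coordinates to the $q$-th power. It is therefore defined over $\mathbb F_q$, and $x\in T_w$. ∎

**Corollary 6.2.** *There is an integer $\ell_0$ with $C(w^{\ell_0})\subset T_w$ for every letter $w$.*

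*Proof.* Suppose that $C(w^\ell)\not\subset T_w$ for all $\ell$. By (3), $T_w$ is stable under $\Psi_w$. So the sets $C(w^\ell)$ formed inside $S\setminus T_w$ are all nonempty. They decrease, so their invariants $c$ stabilize. Lemma 5.2 gives a periodic point of $\Psi_w$ outside $T_w$, contradicting Lemma 6.1. As $\mathcal W$ is finite, one $\ell_0$ works for all letters. ∎

## 7. Proof of Theorem 3.2

The sequence $(w_n)$ in (1) may contain longer and longer runs of a neutral letter. A direct recurrence argument could then detect only constant states. The next lemma lets us treat all very long runs alike.

**Lemma 7.1.** *There is $N\ge1$ with the following property. Fix words $u_0,\dots,u_j$ and letters $w_1,\dots,w_j$. When all $\ell_i$ are sufficiently large,*
$$c(u_0w_1^{\ell_1}u_1\cdots w_j^{\ell_j}u_j)$$
*depends only on the classes of the $\ell_i$ modulo $N$.*

*Proof.* Choose a finite tuple $b$ of elements of $k$ such that $S$ and the graphs in Lemma 4.1 are defined by equations and inequations over $\mathbb F_p[b]$. Let $B$ be the locus of $b$ over $\overline{\mathbb F}_p$. It is an irreducible variety, defined over some $\mathbb F_{p^N}$.

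By Corollary 6.2 and (3), for $\ell\ge\ell_0$ we have, on $k$-points,
$$C(w^\ell u)=x\big(\mathrm{Fr}^{\ell-\ell_0}(Y)\big),\qquad Y=\{y\in\mathfrak F_w(k):x(y)\in C(w^{\ell_0}u)\}.$$
Frobenius is an automorphism of $k$. Applying it to a constructible set just raises the coefficients of the defining formula to the $p$-th power.

Put $Q_i=p^{\ell_i-\ell_0}$. By induction from the right and Chevalley's theorem, $C(u_0w_1^{\ell_1}\cdots u_j)$ is the fibre over
$$\mathbf b=(b,\ b^{Q_1},\ b^{Q_1Q_2},\ \dots,\ b^{Q_1\cdots Q_j})$$
of a constructible family over $\mathbb F_p$ that does not depend on the $\ell_i$.

Fix the classes of the $\ell_i$ modulo $N$. Then $\mathbf b$ lies in a fixed product $B'$ of Frobenius conjugates of $B$. The dimension and the number of top-dimensional components of the fibre closures are constant on a dense open subset $U\subset B'$ defined over $\overline{\mathbb F}_p$ [EGA IV, §9]. It remains to show that $\mathbf b\in U$.

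Choose coordinates $z$ of $b$ that form a transcendence basis of $\overline{\mathbb F}_p(b)$. The corresponding projection of $B'$ to affine space is dominant and generically finite. So it maps $B'\setminus U$ into the zero set of a nonzero polynomial $H$ over $\overline{\mathbb F}_p$. If every $Q_i>\deg H$, the substitution $(z,z^{Q_1},z^{Q_1Q_2},\dots)$ sends distinct monomials of $H$ to distinct monomials in $z$. Hence $H$ does not vanish there, and $\mathbf b\in U$. ∎

**Proposition 7.2.** *The sequence $(w_n)$ in (1) is eventually constant.*

*Proof.* Suppose not. Cut it into maximal runs, and record the run $w^\ell$ as a *block* $(w,\ell)$. This gives an infinite sequence of blocks.

Compactify the positive integers by adding a limit point $\infty_\theta$ to each class $\theta\in\mathbb Z/N$. Call the result $\overline{\mathbb N}$, and put $\mathcal A=\mathcal W\times\overline{\mathbb N}$. By Lemma 7.1, $c$ extends to a locally constant function on each $\mathcal A^j$. Two properties pass to the limit:

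- appending blocks does not increase $c$;
- deleting the first block preserves the condition $c\ne-\infty$.

Let $\Xi\subset\mathcal A^{\mathbb N}$ consist of the sequences in which adjacent blocks have different letters and every prefix has $c\ne-\infty$. It is compact, metrizable and stable under the shift. It is nonempty by (1). Choose a minimal nonempty closed shift-stable subset $\Xi_0$. Every forward orbit in $\Xi_0$ is dense in $\Xi_0$.

For each position $i$ and block $\beta$, the set $\{\omega\in\Xi_0:\omega_i=\beta\}$ is closed, so its boundary in $\Xi_0$ is nowhere dense. There are countably many such sets. By Baire's theorem, some $\omega\in\Xi_0$ lies on none of their boundaries. For every $j$, the sequences with the same first $j$ blocks as $\omega$ then form a neighbourhood of $\omega$ in $\Xi_0$. Hence every prefix of $\omega$ recurs in $\omega$ exactly, and infinitely often.

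Choose $j$ so that $c(\omega_0\cdots\omega_{j-1})$ is minimal. Choose $n\ge2$ with $\omega_{n+i}=\omega_i$ for $0\le i<j$. The prefixes of lengths $j$ and $n+j$ have the same invariant $c$. Replace every occurrence of $\infty_\theta$ in them by one large integer in the class $\theta$. This leaves both invariants unchanged.

Let $u$ and $u'$ be the words spelled by the first $n$ and the first $j$ blocks respectively. The first $n+j$ blocks spell $uu'$, and $u'$ is a prefix of this word. Thus
$$C(uu')\subset C(u'),\qquad c(uu')=c(u')\ne-\infty.$$
By Lemma 5.2, $\Psi_u$ has a periodic point. But $u$ contains two different letters, contradicting Lemma 6.1. ∎

*End of the proof of Theorem 3.2.* Let $w_n=w$ for large $n$. By (1) and Corollary 6.2, $x_n\in T_w$ for large $n$. So the extension $V^{\min I_w}$ attached to $x_n$ is a trivial bundle on $\bar X$. Its frames form a $\mathrm{GL}_r(k)$-torsor $\mathcal T_n$.

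Since $w$ is the identity on $I_w$, Frobenius pullback maps $\mathcal T_{n+1}$ to $\mathcal T_n$. This map is bijective because $k$ is perfect. We may therefore choose $f_n\in\mathcal T_n$ with $F^*f_{n+1}=f_n$, and $E$ is trivial. ∎

## 8. Proofs of the main results

**Theorem B.** Here $s=0$, and $(*)$ is the hypothesis. Apply Proposition 3.1 and Theorem 3.2. ∎

**Theorem A.** First let $X$ be quasi-projective. Choose a normal projective compactification on which every test valuation of Proposition 2.3 without a centre on $X$ is a boundary divisor. Étale covers are unramified at valuations centred on $X$. So a Galois étale cover that is tame at $v_1,\dots,v_s$ is tame, and $(*)$ holds. Apply Proposition 3.1 and Theorem 3.2.

In general, Chow's lemma gives a projective birational map $\pi:X'\to X$ with $X'$ normal and quasi-projective. Since $X$ is normal, $\pi_*\mathcal O_{X'}=\mathcal O_X$ and the fibres of $\pi$ are connected.

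Run the argument for $\pi^*E$, adding one condition to the definition of a state: its bundle is trivial on every geometric fibre of $\pi$. This condition is constructible. It holds for the $x_n$ and for all constant objects.

The hypothesis $(*)$ was used only to trivialize the torsor $P$ in Lemma 6.1. As before, $P$ is tame. On each reduced geometric fibre of $\pi$ its Frobenius matrix is constant, so $P$ is trivial there by Lang's theorem. A finite étale cover that is trivial on the geometrically connected fibres of a proper surjection descends [SGA 1, IX, §6]. So $P$ comes from a tame cover of $X$ and is trivial.

Hence $\pi^*E$ is trivial. Its compatible frames descend to $X$, so $E$ is trivial. ∎

**Corollary C.** The universal tame cover of $X$ is a normal variety with trivial tame fundamental group. By Lemma 2.2 and Theorem A, it trivializes $E$. Galois descent gives the representation. ∎
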